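\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=28mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\CB}{\mathbf C}
\newcommand{\EB}{\mathbf E}
\newcommand{\bG}{\mathbf G}
\newcommand{\bT}{\mathbf T}
\newcommand{\bH}{\mathbf H}
\newcommand{\cV}{\mathcal V}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\tr}{\mathrm{tr}}
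\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\un}{\mathrm{un}}
\newcommand{\supp}{\mathsf{supp}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Optimal uniform character bounds]{The optimal exponent in uniform character bounds for finite classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $|\chi(g)|\le\chi(1)^{1-\frac12\log_{|G|}|g^G|}$ for all irreducible characters $\chi$ and all elements $g$ of a finite quasisimple group $G$ of Lie type of sufficiently large rank, over any field. The constant $\frac12$ is best possible. We also find the asymptotically optimal exponent for each size of centralizer, namely $\sqrt{\log_{|G|}|\CB_G(g)|}$. As an application, the random walk generated by any conjugacy class of sublinear support has cutoff.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a finite group, $\chi$ an irreducible character of $G$, and $g\in G$. The ratio $|\chi(g)|/\chi(1)$ equals $1$ if $g$ is central, and in a quasisimple group one expects it to decay as the class $g^G$ grows. For the finite quasisimple groups of Lie type, Larsen and Tiep \cite[Theorem A]{LT1} proved that
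$$|\chi(g)|\le\chi(1)^{1-c\frac{\log|g^G|}{\log|G|}}$$
with an absolute constant $c>0$. Their proof gives $c$ of the order of $10^{-29}$. We determine the best value of $c$ in large rank.

\begin{theorema}\label{A}
There exists $r_0$ such that for every finite quasisimple group $G$ of Lie type of rank at least $r_0$, every $\chi\in\Irr(G)$, and every $g\in G$,
$$|\chi(g)|\le\chi(1)^{1-\frac12\frac{\log|g^G|}{\log|G|}}.$$
The constant $\frac12$ cannot be increased, in any family of classical groups over any field.
\end{theorema}

The true exponent is not linear in $\log|g^G|$. It is given by the next result.

\begin{theorema}\label{B}
For every $\eps>0$ there exists $r_\eps$ such that for every finite quasisimple group $G$ of Lie type of rank at least $r_\eps$, every $\chi\in\Irr(G)$, and every $g\in G$,
$$\frac{|\chi(g)|}{\chi(1)}\le\chi(1)^{-(1-\eps)(1-\sqrt x)},\qquad\text{where } x=\frac{\log|\CB_G(g)|}{\log|G|}.$$
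\end{theorema}

Example \ref{sharp} shows that $1-\sqrt x$ is optimal for every $0<x<1$, and Example \ref{transv} shows that $\eps$ cannot be omitted.

The \emph{support} $\supp(g)$ of an element of a classical group is the codimension of its largest eigenspace on the natural module, over the algebraic closure. By \cite[Theorem 5.5]{LT1}, $|\chi(g)|/\chi(1)\le\chi(1)^{-\sigma\,\supp(g)/n}$ in dimension $n$, with $\sigma\approx7\cdot10^{-29}$. For small support we obtain the optimal value $\sigma=1$.

\begin{theorema}\label{C}
There exists $\eps_0>0$ such that if $n$ is sufficiently large, $G$ is $\SL_n(q)$, $\SU_n(q)$, $\Sp_n(q)$ or $\Spin^\pm_n(q)$, and $g\in G$ has $\supp(g)\le\eps_0n$, then for all $\chi\in\Irr(G)$,
$$\frac{|\chi(g)|}{\chi(1)}\le(1+q^{-n/400})\,\chi(1)^{-\supp(g)/n}.$$
\end{theorema}

Sharp exponents were previously known for special elements or special characters. Bezrukavnikov, Liebeck, Shalev and Tiep \cite{BLST} treated elements whose centralizer lies in a split Levi subgroup, in good characteristic, and Taylor and Tiep \cite{TT} extended this to non-split Levi subgroups. The constant $\frac12$ already appears in \cite{BLST}. These bounds carry a factor growing with the rank, so they are most effective when $q$ is large compared to the rank. Larsen and Tiep \cite{LT2} gave asymptotic formulas for $\chi(g)$ when $\chi$ has level $O(\sqrt n)$, for linear and unitary groups and for orthogonal groups in odd characteristic. Guralnick, Larsen and Tiep \cite{GLT1,GLT2} showed that $|\CB_G(g)|\le|G|^\delta$ implies $|\chi(g)|\le\chi(1)^\eps$ for some $\delta=\delta(\eps)>0$. We use their theorem, and Theorem \ref{B} shows that in large rank any $\delta<\eps^2$ will do. Bounds with sharp exponents are also known for symmetric groups \cite{LaSh,OTT} and for compact classical groups \cite{AGKL}.

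Our results concern large rank only. We have not computed $r_0$, and we do not decide whether $c=\frac12$ is valid in bounded rank, in particular for the exceptional groups. Nor do we prove that $\sigma=1-o(1)$ is valid when $\supp(g)>\eps_0n$.

\smallskip
As an application, we show that the random walk generated by a non-central class of support $s=o(n)$ has cutoff at time $n/s$; see Corollary \ref{cutoff}. The order of magnitude of the mixing time was found in \cite{LT1}, and transvections in $\SL_n(q)$ were treated by Hildebrand \cite{Hi}.

\smallskip
The proof has two parts. In the first, we bound the projection of $\chi$ to the space of uniform functions, using the orthogonality of Green functions and an inequality for root subsystems. We then pass to $\chi$ itself by two positivity arguments, one with tensor powers of $\chi$ and one with convolution powers of $g^G$. Each loses something because the power must be an integer, but the smaller of the two losses is always affordable. Tensor powers were used in \cite{GLT1,GLT2} and convolution powers in \cite{LT1}. This part gives the exponent $\sqrt x+o(1)$, which suffices unless $g$ has small support.

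In the second part, we handle small support. For characters of low degree we use the notion of rank due to Howe \cite{Ho} and developed for finite groups by Gurevich and Howe \cite{GH}. The estimates we need are proved directly, without the theta correspondence, and hold in all characteristics. For the remaining characters we use a sharpened form of the bootstrapping in \cite[\S5]{LT1}.

\smallskip
Section 2 contains counting lemmas. Section 3 treats uniform projections, and section 4 deduces bounds for irreducible characters. Section 5 deals with characters of low degree. In section 6 we prove Theorems \ref{A}--\ref{C} and give the examples, and section 7 contains the application.

\section{Counting lemmas}

This section collects two facts about root systems and three about the natural module.

Unless stated otherwise, $G$ is one of $\SL_n(q)$, $\SU_n(q)$, $\Sp_n(q)$, $\Spin_n^\pm(q)$, with $n$ even in the last case if $q$ is even. Every finite quasisimple group of Lie type of large rank has the form $G/Z$, where $Z$ is central of order at most $n$. We always assume that $n$ is large. All terms $O(\cdot)$ and $o(1)$ refer to $n\to\infty$ and are uniform in $q$, in the element, and in the character.

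Write $\lg=\log_{|G|}$ and $\tau_\chi=\chi/\chi(1)$. For $g\in G$ and $\chi\in\Irr(G)$, define $\alpha=\alpha(g)$, $\xi=\xi(g)$, $\beta=\beta(\chi)$ and $\eta=\eta(\chi)$ in $[0,1]$ by
$$|\CB_G(g)|=|G|^{\alpha^2},\qquad\chi(1)^2=|G|^{1-\beta^2},\qquad\xi=1-\alpha,\qquad\eta=1-\beta.$$
We use two standard facts freely. The class number $k(G)$ is $q^{O(n)}$ \cite{FG}. If the centralizer of $g$ in the algebraic group has dimension $d$, then $|\CB_G(g)|=q^{d+O(n)}$, because its component group has order $2^{O(n)}$ (see \cite{LS}).

Let $\Phi$ be the root system of $G$. A \emph{subsystem} is a subset $\Psi\subseteq\Phi$ stable under the group $W(\Psi)$ generated by its reflections. Put $\|\Psi\|=\sqrt{|\Psi|/|\Phi|}$. The next lemma rests on the commutative case of an inequality of Audenaert \cite{Au}.

\begin{lem}\label{intersect}
Any two subsystems satisfy $\|\Psi_1\cap\Psi_2\|\ge\|\Psi_1\|+\|\Psi_2\|-1-o(1)$.
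\end{lem}

\begin{proof}
Let $I=\{1,\ldots,n\}$ in type $A$. Otherwise let $I=\{\pm1,\ldots,\pm\lfloor n/2\rfloor\}$, and put $e_{-i}=-e_i$. All but $O(n)$ roots have the form $e_i-e_j$ with $i\ne\pm j$. For a subsystem $\Psi$, the reflections in its roots of this form generate a group whose orbits partition $I$. For $i\neq\pm j$, we have $e_i-e_j\in\Psi$ if and only if $i$ and $j$ lie in the same part.

Let $p_{ab}$ be the proportion of $I$ lying in the $a$th part for $\Psi_1$ and the $b$th part for $\Psi_2$. Up to $o(1)$, the numbers $\|\Psi_1\cap\Psi_2\|$, $\|\Psi_1\|$, $\|\Psi_2\|$ are the Euclidean norms of $p=(p_{ab})$ and of its two marginals $p',p''$. Put $y=p'/\|p'\|$ and $z=p''/\|p''\|$. Since $(1-y_a)(1-z_b)\ge0$,
$$\|p'\|+\|p''\|-1=\sum_{a,b}p_{ab}(y_a+z_b-1)\le\sum_{a,b}p_{ab}y_az_b\le\|p\|.\qedhere$$
\end{proof}

For an irreducible character $\phi$ of a Weyl group, let $\mathbf b_\phi$ be the least $j$ such that $\phi$ occurs in the $j$th symmetric power of the reflection representation. The following is a form of Macdonald's construction \cite{Ma}.

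\begin{lem}\label{macd}
Let $\Phi'$ be a subsystem and $\phi\in\Irr(W(\Phi'))$. There is a subsystem $\Psi\subseteq\Phi'$ with $|\Psi|\ge2\mathbf b_\phi-2n$ such that $\phi|_{W(\Psi)}$ contains $\sgn$.
\end{lem}

\begin{proof}
We work with one irreducible component of $\Phi'$ at a time and use the formulas for $\mathbf b_\phi$ in \cite[Chapter 5]{GP}. Write $\mathsf n(\lambda)=\sum_i\binom{\lambda'_i}2$. In type $A$, the character labeled by $\lambda$ has $\mathbf b_\phi=\mathsf n(\lambda)$, and we take $\Psi=\prod_iA_{\lambda_i'-1}$. In types $B_k$ and $C_k$, the character labeled by $(\lambda,\mu)$ has $\mathbf b_\phi\le2\mathsf n(\lambda)+2\mathsf n(\mu)+k$. We take $\Psi=\prod_iD_{\lambda'_i}\times\prod_iD_{\mu'_i}$, which has $2\mathsf n(\lambda)+2\mathsf n(\mu)$ positive roots. In type $D_k$, $\phi$ is a constituent of the restriction of such a character, and a $W(B_k)$-conjugate of the same $\Psi$ works.
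\end{proof}

We treat all types together by viewing $G$ as acting on $V=E^n$ and preserving a non-degenerate form $(\cdot\,,\cdot)$, together with a quadratic form in the orthogonal case. Here $E=\F_q$ for $\Sp$ and $\Spin$, and $E=\F_{q^2}$ for $\SU$. For $\SL$, we take $E=\F_q\times\F_q$ with the involution exchanging the factors. Then $V$ is the sum of the natural module and its dual, ``subspace'' means free $E$-submodule, and dimensions are taken over $E$.

Put $Q=|E|$. Let $\nu=0$ in the symplectic case, $\nu=1$ in the orthogonal case, and $\nu=\frac12$ otherwise. Then
$$\log_Q|G|=n(n+1-2\nu)/2+O(1).$$
Let $n'=n-1$ in the orthogonal case and $n'=n$ otherwise.

Every $s$-dimensional subspace lies in a non-degenerate one of dimension at most $2s$. If $\supp(g)=s<n/2$, then $g$ has a \emph{primary eigenvalue} $\lambda\in E$, with $\lambda\bar\lambda=1$, such that $(g-\lambda)V$ has dimension $s$ and orthogonal complement $\Ker(g-\lambda)$. We also need the following bound, obtained by counting subspaces. A uniformly random $a\times b$ matrix over a field with $q_1$ elements satisfies
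\begin{equation}\label{corank}
\mathbf P[\text{rank}\le b-i]\le4q_1^{-i(a-b)}.
\end{equation}

\begin{lem}\label{tuples}
Let $s\le n/4$. The linearly independent $s$-tuples in $V$ with given inner products and norms form one $G$-orbit, of length $(1+o(1))\,Q^{sn-\binom s2-\nu s}$.
\end{lem}

\begin{proof}
Transitivity follows from Witt's lemma, since the determinant and spinor norm can be corrected on a large non-degenerate subspace orthogonal to the tuple. Once $i$ vectors are chosen, the next one lies in an affine subspace of dimension $n-i$, on which the norm has rank at least $n-2i\ge n/2$. The usual Gauss sum estimate gives $(1+O(q^{-n/5}))Q^{n-i-\nu}$ choices, and the dependent ones are absorbed in the error term.
\end{proof}

\begin{lem}\label{size}
If $s=\supp(g)\le n/4$ and $Z\le G$ is central, then
$$\frac sn-O\Bigl(\frac{s^2}{n^2}\Bigr)\le\frac{\log|g^G|}{2\log|G|}\le\frac{\log|g^G|}{2\log|G/Z|}\le\frac s{n'+1/4}.$$
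\end{lem}

\begin{proof}
Assume $s\ge1$, and let $A=(g-\lambda)V$. The centralizer of $g$ stabilizes $A$. By Lemma \ref{tuples}, the orbit of the subspace $A$ has length $Q^{sn-O(s^2)}$, which gives the lower bound.

If $y\in G$ fixes $A$ pointwise, then $(y-1)V\subseteq A^\perp$, so $(y-1)(g-\lambda)=0=(g-\lambda)(y-1)$. Thus $y$ commutes with $g$ on $V$. Let $\iota$ be the order of the kernel of $G$ on $V$; it is $2$ for spin groups with $q$ odd and $1$ otherwise. By Lemma \ref{tuples},
$$\log_Q|g^G|\le s\bigl(n-\nu+\log_Q\iota+o(1)\bigr).$$
Dividing by $n(n+1-2\nu)-O(\log n)$ gives at most $s/(n+1-\nu-\log_Q\iota-o(1))$. This suffices because $\log_32<3/4$.
\end{proof}

The last lemma sharpens \cite[Proposition 5.4]{LT1}.

\begin{lem}\label{product}
Let $s=\supp(g)\ge1$ and $ks\le n/4$, and let $h$ be a product of $k$ independent uniformly random conjugates of $g$. Then $\supp(h)\le ks$, and
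$$\mathbf P[\supp(h)\le ks-i]\le Q^{-i(n-ks)/2+O(ks^2+n)}.$$
\end{lem}

\begin{proof}
On $V$ we can write $g=\lambda(1+A\omega A^*)$, where $A\colon E^s\to V$ is injective, $A^*$ is its adjoint, and $\omega\in\GL_s(E)$. The $j$th conjugate is obtained by replacing $A$ with a random element $A_j$ of its $G$-orbit. Expanding the product gives $\lambda^{-k}h-1=BMB^*$, where $B=(A_1,\ldots,A_k)$ and $M$ is block triangular with diagonal blocks $\omega$. Hence
$$Q^{ks}\ge Q^{\supp(h)}\ge Q^{ks}/|\Ker B|^2.$$
By Lemma \ref{tuples}, the law of $B$ is at most $Q^{O(ks^2)}$ times the uniform law on $\Hom(E^{ks},V)$. Now bound the probability that $|\Ker B|\ge Q^{i/2}$ using \eqref{corank}, applied to each factor of $E$.
\end{proof}

\section{Bounds for uniform projections}

The main result of this section is Proposition \ref{uniform}. It bounds the part of a character which is seen by Deligne--Lusztig characters, in terms of $\alpha$ and $\beta$ alone.

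Write $G=\bG^F$ with $\bG$ simply connected. Choose a regular embedding $\bG\subseteq\tilde\bG$, where $\tilde\bG$ has connected center and rank $r=O(n)$, and put $\tilde G=\tilde\bG^F$. Centralizers of semisimple elements in $\tilde\bG$ and in its dual are connected. Both $|\tilde G:G|$ and $k(\tilde G)$ are $q^{O(n)}$.

Fix an $F$-stable maximal torus $\bT$, with Weyl group $W$ and cocharacter lattice $Y$. On $Y$ we have $F=qF_0$ with $F_0$ of finite order. The map $y\mapsto(wF-1)y$ identifies $\bT^{wF}\subset Y\otimes\mathbb Q/Y$ with $Y/(wF-1)Y$. So the characters $\theta_{w,t}$ of $\bT^{wF}$ correspond to the $t\in\Hom(Y,\C^\times)$ with $t\circ wF=t$. Let $R_w(t)$ be the associated Deligne--Lusztig character. Put $\Phi_t=\{\gamma\in\Phi:t(\gamma^\vee)=1\}$ and $W_t=W(\Phi_t)$. For given $t$, the $w$ with $t\circ wF=t$ form a coset of $W_t$, if there are any.

A class function is \emph{uniform} if it is a linear combination of the $R_w(t)$. We write $f_\un$ for the orthogonal projection of $f$ to the uniform functions. If an irreducible character $\phi$ of a Weyl group is stable under Frobenius, $\tilde\phi$ denotes a real extension to the corresponding coset. We use the following results, all valid for every $q$.

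\smallskip
(U1) \cite[4.23, 4.26]{Lu1}; see also \cite[\S4.2]{GM}. For $\rho\in\Irr(\tilde G)$, let $A(\rho)$ be the degree of its degree polynomial, so that $\rho(1)=q^{A(\rho)+O(n\log n)}$. We have $\langle\rho,R_w(t)\rangle=0$ unless $t$ lies in a certain $W$-orbit. For $t$ in that orbit, as a function of $w$ in the above coset,
$$\langle\rho,R_w(t)\rangle=\sum_{\phi'}c_{\phi'}\tilde\phi'(wF),\qquad|c_{\phi'}|\le1.$$
Here $\phi'$ runs over the Frobenius-stable members of one family in $\Irr(W_t)$. In terms of Lusztig's $\mathbf a$-invariant, each satisfies
$$|\Phi|/2-A(\rho)=\mathbf a_{\phi'\otimes\sgn}\le\mathbf b_{\phi'\otimes\sgn}.$$
In particular, the uniform functions are spanned by almost characters, each of which involves only one value of $A$. As the regular character is uniform, it follows that $\sum_{A(\rho)=A}\rho(1)\rho$ is uniform for every $A$.

\smallskip
(U2) \cite[\S8]{Ge1}; see also \cite[\S2.7]{GM}. If $\mathcal C$ is an $F$-stable conjugacy class of $\tilde\bG$, then the characteristic function of $\mathcal C^F$ is uniform.

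\smallskip
(U3) \cite[Theorem 24.4]{Lu2}, \cite{Lu3}, \cite[Theorem 5.5]{Sh}; see the summary in \cite[\S2]{Ge2}. Let $\bH$ be connected reductive, with Weyl group $W_{\bH}$ and Green functions $Q_w$. For $F$-stable $\phi\in\Irr(W_\bH)$, put
$$Q_\phi=|W_\bH|^{-1}\sum_w\tilde\phi(wF)Q_w.$$
For unipotent $u$, put $d_u=\frac12(\dim\CB_\bH(u)-\operatorname{rank}\bH)$. The Springer correspondence attaches a unipotent class to $\phi$, and we let $d_\phi$ be the value of $d_u$ on it. Then $d_\phi\le\mathbf b_\phi$ \cite[1.1]{Sp}. There are functions $Y_\phi$, each supported on the class attached to $\phi$, such that $Q_\phi-q^{d_\phi}Y_\phi$ is a linear combination of the $Y_{\phi'}$ with $d_{\phi'}>d_\phi$.

Consequently, if $f$ is a linear combination of Green functions, then the function which agrees with $f$ where $d_u\ge d$ and vanishes elsewhere is a linear combination of the $Q_\phi$ with $d_\phi\ge d$.

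\begin{prop}\label{uniform}
Let $g\in G$, and let $\rho\in\Irr(\tilde G)$ lie over $\chi\in\Irr(G)$. Then
$$\lg|\rho_\un(g)|^2\le\alpha^2-\max(\alpha+\beta-1,0)^2+o(1).$$
\end{prop}

\begin{proof}
Let $g=\sigma u$ be the Jordan decomposition, and let $\bH=\CB_{\tilde\bG}(\sigma)$. Take $\bT$ maximally split in $\bH$, and let $\Phi_\sigma$ and $W_\sigma$ be the root system and Weyl group of $\bH$. The character formula for $R_w(t)$ shows that the function $f(v)=\rho_\un(\sigma v)$ on the unipotent elements of $\bH^F$ is
$$f=\frac1{|W_\sigma|}\sum_{w\in W_\sigma}c(w)Q_w,\qquad c(w)=\sum_{t\circ wF=t}\langle\rho,R_w(t)\rangle\,\theta_{w,t}(\sigma).$$

(a) Let $h$ agree with $f$ where $d_v\ge d_u$ and vanish elsewhere. By (U3), $h=\sum_{d_\phi\ge d_u}h_\phi Q_\phi$. The orthogonality relations for Green functions give
$$\|h\|^2=\frac1{|W_\sigma|}\sum_w\frac{|\sum_\phi h_\phi\tilde\phi(wF)|^2}{|\bT^{wF}|}\ge(q+1)^{-r}\sum_\phi|h_\phi|^2$$
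and
$$\kappa_\phi:=\langle f,Q_\phi\rangle=\frac1{|W_\sigma|}\sum_w\frac{c(w)\tilde\phi(wF)}{|\bT^{wF}|}.$$
On the other hand, $\|h\|^2=\langle f,h\rangle=\sum\bar h_\phi\kappa_\phi$ and $|f(u)|^2\le|\CB_{\tilde G}(g)|\,\|h\|^2$. By Cauchy--Schwarz and $|W|=2^{O(n\log n)}$,
\begin{equation}\label{trunc}
|\rho_\un(g)|^2\le|G|^{\alpha^2+o(1)}\max_{d_\phi\ge d_u}|\kappa_\phi|^2.
\end{equation}

(b) Fix $t$, and put $W_{\sigma,t}=W(\Phi_\sigma\cap\Phi_t)$. The $w\in W_\sigma$ with $t\circ wF=t$ form a union of cosets $W_{\sigma,t}w_0$. We claim that $\theta_{w,t}(\sigma)$ is constant on each of them. Let $y\in Y\otimes\mathbb Q$ represent $\sigma$, so that $\theta_{w,t}(\sigma)=t((wF-1)y)$. If we multiply $w$ on the left by the reflection in $\gamma\in\Phi_\sigma\cap\Phi_t$, the argument of $t$ changes by $-\langle\gamma,wFy\rangle\gamma^\vee$. The coefficient is an integer because $wFy$ also represents $\sigma$. Since $t(\gamma^\vee)=1$, the claim follows.

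Let $S^j$ be the $j$th symmetric power of $Y\otimes\C$. Then
$$|\bT^{wF}|^{-1}=q^{-r}\sum_{j\ge0}q^{-j}\tr\bigl((wF_0)^{-1},S^j\bigr).$$
By (U1) and the claim, $\kappa_\phi$ is a linear combination of the sums
\begin{equation}\label{inner}
q^{-j}\sum_{w\in W_{\sigma,t}w_0}\tilde\phi(wF)\,\tilde\phi'(wF)\,\tr\bigl((wF_0)^{-1},S^j\bigr).
\end{equation}
The coefficients have absolute value at most $1$, and there are $2^{O(n\log n)}$ sums for each $j$. Each of the three factors in \eqref{inner} is a sum of matrix coefficients of a self-dual representation of $W_{\sigma,t}$. So \eqref{inner} vanishes unless
\begin{equation}\label{invariant}
(\phi\otimes\phi'\otimes S^j)^{W_{\sigma,t}}\ne0.
\end{equation}

(c) Suppose that \eqref{invariant} holds and $d_\phi\ge d_u$. Apply Lemma \ref{macd} to $\phi$ and to $\phi'\otimes\sgn$. We obtain $\Psi_1\subseteq\Phi_\sigma$ and $\Psi_2\subseteq\Phi_t$ such that $\phi$ occurs in $\mathrm{Ind}_{W(\Psi_1)}^{W_\sigma}\sgn$ and $\phi'$ occurs in $\mathrm{Ind}_{W(\Psi_2)}^{W_t}1$, with
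$$|\Psi_1|\ge2d_u-2n=(\alpha^2-o(1))|\Phi|,\qquad|\Psi_2|\ge|\Phi|-2A(\rho)-2n=(\beta^2-o(1))|\Phi|.$$
By \eqref{invariant} and Mackey's formula, there are $w_1\in W_\sigma$ and $w_2\in W_t$ such that $S^j$ contains the sign character of
$$W_{\sigma,t}\cap W(w_1\Psi_1)\cap W(w_2\Psi_2).$$
This group contains $W(\Psi)$, where $\Psi=w_1\Psi_1\cap w_2\Psi_2$. A polynomial which is anti-invariant under $W(\Psi)$ is divisible by the product of the positive coroots of $\Psi$. Hence $2j\ge|\Psi|$, and Lemma \ref{intersect} gives $j\ge J$ for an integer $J$ with
$$0\le2J=\bigl(\max(\alpha+\beta-1,0)^2-o(1)\bigr)|\Phi|.$$

As $J=O(n^2)$, we have $\sum_{j\ge J}q^{-j}\dim S^j\le q^{-J}2^{O(n\log n)}$. Thus $|\kappa_\phi|\le q^{-J}2^{O(n\log n)}$, and \eqref{trunc} completes the proof.
\end{proof}

\section{Character bounds for elements with large support}

We now pass from uniform projections to irreducible characters. The outcome is Theorem \ref{additive}, which gives the optimal exponent with an additive error $o(1)$. This is enough when $\supp(g)$ is at least a fixed multiple of $n$.

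Put $e_b(a)=a^2-\max(a-b,0)^2$. For $a,b\ge0$ and $k\ge1$,
\begin{equation}\label{max}
k\,e_b(a)-a^2\le(k^2-k)b^2.
\end{equation}
Indeed, the left side is $(k-1)a^2$ if $a\le b$, and $(k^2-k)b^2-(a-kb)^2$ otherwise. The bound in Proposition \ref{uniform} is $e_\eta(\alpha)+o(1)$. Since $\alpha-\eta=\beta-\xi$, we also have
\begin{equation}\label{sym}
e_\eta(\alpha)-(1-\beta^2)=e_\xi(\beta)-(1-\alpha^2).
\end{equation}

\begin{prop}\label{moments}
For all $g\in G$, $\chi\in\Irr(G)$, and integers $k\ge1$,
$$\lg|\tau_\chi(g)|^2\le-2\xi\eta+\frac1k\min\bigl((\alpha-k\eta)^2,(\beta-k\xi)^2\bigr)+o(1),$$
where the term $o(1)$ does not depend on $k$.
\end{prop}

\begin{proof}
(a) Choose $\rho$ over $\chi$, and let $\Xi$ be the restriction to $G$ of $\sum_{A(\rho')=A(\rho)}\rho'(1)\rho'$. By (U1), this sum equals its uniform projection, and every $\rho'$ in it has degree $\chi(1)|G|^{o(1)}$. So Proposition \ref{uniform} gives
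$$|\Xi(h)|^2\le\chi(1)^2|G|^{e_\eta(\alpha(h))+o(1)}\qquad(h\in G).$$
The character $\Xi$ contains $\chi$ at least $\chi(1)$ times. Summing over classes and using \eqref{max}, we get
$$\frac{|\chi(g)|^{2k}}{|\CB_G(g)|}\le\langle\chi^k,\chi^k\rangle\le\frac{\langle\Xi^k,\Xi^k\rangle}{\chi(1)^{2k}}\le k(G)\,|G|^{(k^2-k)\eta^2+k\cdot o(1)}.$$
Hence $\lg|\chi(g)|^2\le\alpha^2/k+(k-1)\eta^2+o(1)$. Subtracting $\lg\chi(1)^2=2\eta-\eta^2$ gives the first bound.

(b) Let $\mathcal C$ be the class of $g$ in $\bG$. For $\psi\in\Irr(G)$, let $\tau_\psi^\flat$ be the average of $\tau_\psi$ over $\mathcal C^F$. Since $\mathcal C^F$ is $\tilde G$-stable, $\tau^\flat_\psi$ is also the average of $\rho/\rho(1)$ for any $\rho$ over $\psi$. By (U2), we may replace $\rho$ by $\rho_\un$ in this average. Proposition \ref{uniform} and \eqref{sym} now give
$$\lg|\tau^\flat_\psi|^2\le e_\xi(\beta(\psi))-(2\xi-\xi^2)+o(1).$$

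By the Frobenius formula, $|G|^{-1}\sum_\psi\psi(1)^2|\tau_\psi(g)|^{2k}$ is the probability that
$$g_1\cdots g_k=g_{k+1}\cdots g_{2k}$$
for independent uniform $g_i\in g^G$. The same holds with $\tau^\flat_\psi$ and $\mathcal C^F$ in place of $\tau_\psi(g)$ and $g^G$. Enlarging $g^G$ to $\mathcal C^F$ can only increase the number of solutions, and $|\mathcal C^F|\le q^{O(n)}|g^G|$. Using \eqref{max} again,
$$\chi(1)^2|\tau_\chi(g)|^{2k}\le q^{O(kn)}\sum_\psi\psi(1)^2|\tau^\flat_\psi|^{2k}\le|G|^{(1-k\xi)^2+k\cdot o(1)}.$$
The second bound follows, since $(1-k\xi)^2-(1-\beta^2)=(\beta-k\xi)^2-2k\xi\eta$.
\end{proof}

\begin{cor}\label{coarse}
For all $g\in G$ and $\chi\in\Irr(G)$ we have
\begin{enumerate}[\rm(i)]
\item $\lg|\tau_\chi(g)|\le-\xi\eta+\xi^2/2+o(1)$;
\item $|\chi(g)|\le|G|^{o(1)}\chi(1)^\alpha$.
\end{enumerate}
\end{cor}

\begin{proof}
Both statements are trivial if $\xi\eta=0$, so assume otherwise. For (i), choose $k\ge1$ with $|\beta-k\xi|\le\xi$.

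For (ii), note that $\lg\chi(1)^{-2\xi}=-2\xi\eta+\xi\eta^2$. So it suffices to find $k$ for which the middle term in Proposition \ref{moments} is at most $\xi\eta^2$. If $\xi+\eta\ge1$, take $k=1$ and use $\xi+\eta-1\le\xi\eta$.

Otherwise $\alpha/\eta$ and $\beta/\xi$ exceed $1$. Let $k_1$ and $k_2$ be the integers nearest to them. One of the choices $k=k_1,k_2$ makes the middle term at most
$$\min\bigl(\eta^2/4k_1,\ \xi^2/4k_2\bigr).$$
If $\xi\ge\frac14$, the first entry is at most $\xi\eta^2$. If $\xi<\frac14\le\eta$, the second is. If $\xi,\eta<\frac14$, then $k_1\ge2\alpha/3\eta\ge1/2\eta$, and likewise $k_2\ge1/2\xi$. The minimum is then at most $\frac12\min(\xi,\eta)^3\le\xi\eta^2$.
\end{proof}

The factor $|G|^{o(1)}$ is too large for characters of low degree. We remove it by the amplification method of \cite{GLT1,GLT2}.

\begin{thm}\label{additive}
For all $g\in G$ and $\chi\in\Irr(G)$ we have $|\chi(g)|\le\chi(1)^{\alpha+o(1)}$.
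\end{thm}

\begin{proof}
Fix $\eps>0$. By \cite[Theorem 1.3]{GLT2}, there is $\delta>0$, depending only on $\eps$, such that $|\chi(h)|\le\chi(1)^\eps$ whenever $|\CB_G(h)|\le|G|^\delta$. If $\chi(1)\ge|G|^{\delta/8}$, we are done by Corollary \ref{coarse}(ii).

If $1<\chi(1)<|G|^{\delta/8}$, choose $k$ with $|G|^{\delta/8}\le\chi(1)^k\le|G|^{\delta/4}$. Then
$$\langle\chi^k,\chi^k\rangle\le\chi(1)^{2k\eps}+k(G)|G|^{-\delta}\chi(1)^{2k}\le2\chi(1)^{2k\eps}.$$
This bounds the number of irreducible constituents of $\chi^k$, counted with multiplicity, and each has degree at most $\chi(1)^k$. Applying Corollary \ref{coarse}(ii) to them gives
$$|\chi(g)|^k\le|G|^{o(1)}\chi(1)^{k(\alpha+2\eps)}\le\chi(1)^{k(\alpha+3\eps)}$$
once $n$ is large in terms of $\eps$.
\end{proof}

\section{Characters of low degree}

For elements of small support, Theorem \ref{A} leaves very little room, and we need estimates which are exact up to a factor close to $1$. The goal of this section is Proposition \ref{low}. We attach an integer $K$ to $\chi$ and show that, up to such a factor, $|\tau_\chi(g)|\le Q^{-\supp(g)K/2}$ and $\chi(1)\le Q^{n'K/2}$. For related estimates obtained from dual pairs, see \cite{GH,GLT1,LT2}.

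Put
$$m=\lfloor n/20\rfloor,\qquad K_0=\lfloor n/100\rfloor,\qquad\zeta=q^{-n/100}.$$
In this section, $W$ denotes a subspace of $V$, and ``singular'' means totally singular.

Let $W$ be singular of dimension at most $2m$, and write $V=(W\oplus W')\perp V_W$ with $W'$ singular. Let $P_W$ be the stabilizer of $W$ in $G$ and $U_W$ its unipotent radical. By Lemma \ref{tuples}, $P_W$ induces all of $\GL(W)$. The pointwise stabilizer of $W$ is $U_WG_W$, where $G_W$ is the quasisimple group fixing $W\oplus W'$ pointwise.

The elements of $U_W$ acting trivially on $W^\perp$ form a central subgroup $Z_W$, and $U_W/Z_W\cong W\otimes V_W$. The group $Z_W$ contains the elements
$$z(w,w')\colon v\mapsto v+(v,w')w\pm(v,w)w'\qquad(w,w'\in W),$$
where the sign is $+$ only in the symplectic case. Fix a non-trivial character $\psi$ of $E$ factoring through the trace to the prime field. A character $\theta$ of $Z_W$ determines a reflexive sesquilinear form $b_\theta$ on $W$ by $\theta(z(w,w'))=\psi(b_\theta(w,w'))$. This form is alternating in the orthogonal case. It determines $\theta$, except for $\Sp$ with $q$ even, where $\theta$ corresponds to a quadratic form with polarization $b_\theta$. The \emph{rank} of $\theta$ is the rank of $b_\theta$.

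Suppose $b_\theta$ has rank $k$ and radical $R$. The commutator relations in $U_W$ show that the pairing $\theta([y,y'])$ on $W\otimes V_W$ has radical $R\otimes V_W$. Hence:
\begin{quote}
$(*)$\quad Every irreducible character of $U_W$ over $\theta$ has degree $Q^{k(n-2\dim W)/2}$ and vanishes off the preimage of $R\otimes V_W$. If $R=0$, there is only one such character.
\end{quote}

Let $\cV$ be a unitary representation affording a non-trivial $\chi\in\Irr(G)$, and let $\cV_\theta$ be the $\theta$-eigenspace of $Z_W$. For operators on $\cV$, put $\|T\|^2=\tr(T^*T)/\chi(1)$. Let $\Pi_{W,k}$ be the projection onto the sum of the $\cV_\theta$ with $\theta$ of rank at most $k$. Write $\pi_k$ for $\|\Pi_{W,k}\|^2$ when $\dim W=m$, and $\hat\pi_k$ for the same quantity when $\dim W=2m$. Restriction cannot increase the rank, so $\hat\pi_k\le\pi_k$.

Let $K_\chi$ be the largest rank of a character of $Z_W$ occurring in $\cV$ when $\dim W=2m$. Then $K_\chi\ge1$, since $G$ is quasisimple. Put $K=\min(K_\chi,K_0)$.

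\begin{lem}\label{tail}
For $0\le k<K$ we have $\pi_k\le(64\zeta)^{K-k}$.
\end{lem}

\begin{proof}
Let $\hat W$ be singular of dimension $2m$, and let $b$ be a form on $\hat W$ of rank at least $l$, where $k<l\le K$. We claim that the restriction of $b$ to a random $m$-dimensional subspace has rank at most $k$ with probability at most $\zeta^{l-k}$.

Choose independent uniform vectors $v_i,v'_i\in\hat W$ for $1\le i\le\lfloor m/2\rfloor$, and extend their span randomly to an $m$-dimensional subspace. It suffices to consider the rank of the matrix $(b(v_i,v'_j))$; for $\SL$, we take one of its two components. Apply \eqref{corank} first to the linear forms $b(v_i,\cdot)$ and then to their values at the $v'_j$. The probability that the rank is at most $k$ is at most
$$16(l-k+1)q^{-(l-k)(\lfloor m/2\rfloor-l)}\le\zeta^{l-k},$$
as claimed.

Put $\Delta=\pi_k-\hat\pi_k$. For every $m$-dimensional $W\subset\hat W$, this equals $\|\Pi_{W,k}-\Pi_{\hat W,k}\|^2$. Averaging over $W$ and using the claim, we get
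\begin{equation}\label{Delta}
\Delta\le\zeta(1-\hat\pi_k),\qquad\Delta\le\zeta^{K-k}+\sum_{k<l<K}\pi_l\,\zeta^{l-k}.
\end{equation}

For any singular $m$-spaces $W_1,W_2$, there is a third one, $W_3$, such that $W_1\oplus W_3$ and $W_2\oplus W_3$ are singular $2m$-spaces. Hence $\|\Pi_{W_1,k}-\Pi_{W_2,k}\|\le4\sqrt\Delta$. By Schur's lemma, the average of $\Pi_{W_2,k}$ over all $W_2$ is the scalar $\pi_k$. Therefore
$$\pi_k(1-\pi_k)=\|\Pi_{W_1,k}-\pi_k\|^2\le16\Delta.$$

Since $k<K_\chi$, we have $\hat\pi_k<1$. The first inequality in \eqref{Delta} gives $1-\pi_k\ge(1-\zeta)(1-\hat\pi_k)>0$, and then $\pi_k\le16\zeta/(1-\zeta)\le\frac12$. So $\pi_k\le32\Delta$. The lemma now follows from the second inequality in \eqref{Delta} by descending induction on $k$.
\end{proof}

\begin{lem}\label{ratio}
If $s=\supp(g)\le n/200$, then $|\tau_\chi(g)|\le(1+q^{-n/300})\,Q^{-sK/2}$.
\end{lem}

\begin{proof}
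Choose $W$ of dimension $m$ so that $g$ acts on $W\oplus W'$ as its primary eigenvalue $\lambda$. Then $g$ centralizes $Z_W$ and acts on $W\otimes V_W$ as $1\otimes\lambda^{-1}g$.

Let $\theta$ have rank $k$, and let $\tau_\theta$ be the normalized trace on $\cV_\theta$. Apply Cauchy--Schwarz to the average of the operators $y^{-1}gy$ over $y\in U_W$. This gives
$$|\tau_\theta(g)|^2\le\EB_{y\in U_W}\,\tau_\theta(g^{-1}y^{-1}gy).$$
By $(*)$, the right side is at most the probability that the commutator maps to $0$ in $(W/R)\otimes V_W$. As $\lambda^{-1}g-1$ has rank $s$ on $V_W$, this probability is $Q^{-sk}$. Summing over $\theta$ and using Lemma \ref{tail}, we obtain
$$|\tau_\chi(g)|\le Q^{-sK/2}\Bigl(1+\sum_{i\ge1}\bigl(64\zeta Q^{s/2}\bigr)^i\Bigr).$$
Finally, $\zeta Q^{s/2}\le q^{-n/200}$.
\end{proof}

\begin{lem}\label{degree}
If $K_\chi\le K_0$, then $\chi(1)\le(1+q^{-n/200})\,Q^{n'K/2}$.
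\end{lem}

\begin{proof}
Here $K=K_\chi$, so no character of rank greater than $K$ occurs in $\cV$.

(a) \emph{If $\dim W\le m$ and $\theta$ is a character of $Z_W$ of rank $K$, then each element of $G_W$ acts on $\cV_\theta$ as some element of $\C U_W$ does.} This step follows an idea of Howe \cite{Ho}. The elements of $G_W$ with the stated property form a normal subgroup, so it suffices to find a non-central one.

Let $\hat W=W\oplus W_2$ be singular of dimension $2m$, with $W_2\subset V_W$. Any character $\hat\theta$ of $Z_{\hat W}$ occurring in $\cV_\theta$ has rank exactly $K$. So $\hat W$ is the sum of $W$ and the radical of $b_{\hat\theta}$. It follows that $b_{\hat\theta}$ is determined by its values on $W\times\hat W$, hence by the restriction of $\hat\theta$ to $Z_{\hat W}\cap U_W$. For $w,w'\in W_2$, the element $z(w,w')\in G_W$ therefore acts as a scalar on each eigenspace of $Z_{\hat W}\cap U_W$ in $\cV_\theta$. This proves (a).

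(b) \emph{Let $\hat W$ be singular of dimension $2m$ and $P=P_{\hat W}$. Then $\cV$ has an irreducible $P$-submodule $X$ with $\dim X\ge(1-10^4\zeta)\chi(1)$.} Let $T$ be the orthogonal projection onto a $P$-submodule, and put $p=\|T\|^2$. By conjugating $T$, we obtain an operator $T_{W_1}$ for each singular $2m$-space $W_1$.

If $W\subset\hat W$ has dimension $m$, then $U_W\le P$. By (a), $T$ commutes with $y(1-\Pi_{W,K-1})$ for all $y\in G_W$. Hence $\|yTy^{-1}-T\|\le2\sqrt{\pi_{K-1}}$. The group $G_W$ is transitive on the singular $2m$-spaces containing $W$. So $\|T_{W_1}-T_{W_2}\|\le2\sqrt{\pi_{K-1}}$ whenever $W_1$ and $W_2$ contain a common $m$-space.

Any two singular $2m$-spaces are joined by three such steps. Averaging as in Lemma \ref{tail} gives $p(1-p)\le36\pi_{K-1}\le2304\zeta$. Thus $p$ or $1-p$ is at most $5000\zeta$. Adding the irreducible $P$-constituents of $\cV$ one at a time, we find $X$.

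(c) It remains to bound $\dim X$. Let $\theta$ be a character of $Z_{\hat W}$ occurring in $X$, and let $S$ be its stabilizer in $P$. By Clifford's theorem, $X$ is induced from the irreducible $S$-module $X\cap\cV_\theta$. Since $\hat\pi_{K-1}<\frac12$, the rank of $\theta$ is $K$. Write $\hat W=W_0\oplus R$, where $R$ is the radical of $b_\theta$, and let $\theta_0$ be the restriction of $\theta$ to $Z_{W_0}$.

By $(*)$, $\C U_{W_0}$ acts on $\cV_{\theta_0}$ as a full matrix algebra $\mathfrak A$ of degree $Q^{K(n-2K)/2}$. By (a), the pointwise stabilizer of $W_0$ acts through $\mathfrak A$. The elements $z(w,w')$ with $w\in W_0$ and $w'\in R$ generate a subgroup $Z'\le U_{W_0}$ of order $Q^{K(2m-K)}$, which meets $Z_{W_0}$ trivially. Let $e\in\mathfrak A$ be the projection onto the $Z'$-fixed vectors. By $(*)$, $\mathfrak B=e\mathfrak Ae$ is a full matrix algebra of degree $Q^{K(n-4m)/2}$.

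The group $U_{\hat W}$ fixes $W_0$ pointwise and centralizes $Z'$, so it acts on $e\cV_{\theta_0}$ through $\mathfrak B$. Since $\cV_\theta\subseteq e\cV_{\theta_0}$, comparing degrees with $(*)$ shows that the image of $\C U_{\hat W}$ is all of $\mathfrak B$. Hence the central subgroup $Z_{\hat W}$ acts by scalars, and $e\cV_{\theta_0}=\cV_\theta$.

An element of $P$ which fixes $W_0$ pointwise and stabilizes $R$ preserves $e\cV_{\theta_0}$, and so lies in $S$. These elements induce $\GL(R)$ on $R$, which forces $\theta$ to be trivial on $Z_R$. Thus $\theta$ is pulled back along $\hat W\to\hat W/R$. Let $\Gamma$ be the stabilizer in $\GL(\hat W/R)$ of the character it comes from. Counting surjections $\hat W\to E^K$ gives
$$|P:S|\le Q^{2mK}/|\Gamma|.$$

The group $S$ normalizes $\mathfrak B$, so the elements of $S$ acting through $\mathfrak B$ form a normal subgroup $S_1$. It contains every element of $S$ fixing $W_0$ pointwise. Its image in $\GL(\hat W)$ therefore contains $\GL(R)$. Being normal in the image of $S$, it also contains $[\GL(R),\Hom(W_0,R)]=\Hom(W_0,R)$. Hence $S_1$ contains the kernel of $S\to\Gamma$. The image of $\C S$ on $\cV_\theta$ is thus spanned by at most $|\Gamma|$ translates of $\mathfrak B$, and
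$$\dim X\le\frac{Q^{2mK}}{|\Gamma|}\cdot|\Gamma|^{1/2}Q^{K(n-4m)/2}=Q^{nK/2}|\Gamma|^{-1/2}.$$
In the orthogonal case, $\Gamma=\Sp_K(q)$ has order at least $q^K$. So $\dim X\le Q^{n'K/2}$ in all cases, and (b) finishes the proof.
\end{proof}

\begin{prop}\label{low}
If $\chi(1)\le|G|^{1/200}$ and $s=\supp(g)\le n/200$, then
$$|\tau_\chi(g)|\le(1+q^{-n/400})\,\chi(1)^{-s/n'}.$$
\end{prop}

\begin{proof}
We may assume $\chi\neq1_G$. The inequality of Lemma \ref{degree} also holds when $K_\chi>K_0$, because $|G|^{1/200}\le Q^{n'K_0/2}$. Combine it with Lemma \ref{ratio}.
\end{proof}

\section{Bootstrapping, and proofs of the main theorems}

What remains is the case of small support and large degree. Here Corollary \ref{coarse}(i) has room to spare, and we transfer it to $g$ by multiplying random conjugates, as in \cite[\S5]{LT1}.

\begin{prop}\label{high}
There exists $0<\eps_0\le1/200$ such that if $\chi(1)\ge|G|^{1/200}$ and $s=\supp(g)\le\eps_0n$, then
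$$|\tau_\chi(g)|\le\chi(1)^{-(1+1/800)s/n}.$$
\end{prop}

\begin{proof}
Assume $s\ge1$. Choose $k$ so that $\delta=ks/n$ lies in $[\eps_0,2\eps_0]$. Then $ks^2\le\delta^2n^2$. If $h$ is a product of $k$ independent random conjugates of $g$, then $\tau_\chi(g)^k=\EB[\tau_\chi(h)]$.

By Lemma \ref{product}, $\supp(h)=(\delta-\delta')n$ for some $0\le\delta'\le\delta$, and each value of $\delta'$ has probability at most $|G|^{-\delta'+O(\delta^2)+o(1)}$. For such an $h$, Lemma \ref{size} gives $\xi(h)=\delta-\delta'+O(\delta^2)+o(1)$. So by Corollary \ref{coarse}(i),
$$\lg|\tau_\chi(h)|\le-\eta(\delta-\delta')+O(\delta^2)+o(1).$$
Sum over the $O(n)$ values of $\delta'$, use $\eta\le1$, and divide by $k$. For fixed $\eps_0$, this gives
$$\lg|\tau_\chi(g)|\le-\frac sn\bigl(\eta-O(\eps_0)-o(1)\bigr).$$

Now $\eta=\lg\chi(1)+\eta^2/2$, so $\eta\ge\lg\chi(1)\ge1/200$. For a small enough absolute constant $\eps_0$ and large $n$, the expression in parentheses is at least $\lg\chi(1)+\eta^2/4\ge(1+1/800)\lg\chi(1)$.
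\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Propositions \ref{low} and \ref{high} show that for $s=\supp(g)\le\eps_0n$ and all $\chi$,
\begin{equation}\label{small}
|\tau_\chi(g)|\le(1+q^{-n/400})\,\chi(1)^{-s/n'}.
\end{equation}
Since $n'\le n$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Write the given group as $\bar G=G/Z$, lift the given element $\bar g$ to $g\in G$, and inflate $\chi$ to $G$. We may assume that $\chi(1)\ge2$ and $s=\supp(g)\ge1$. Since $|g^G|/n\le|\bar g^{\bar G}|\le|g^G|$, the number $x=\log_{|\bar G|}|\CB_{\bar G}(\bar g)|$ equals $\alpha^2+o(1)$. We must show that $|\tau_\chi(g)|\le\chi(1)^{-(1-x)/2}$.

Suppose $s\le\eps_0n$. By Lemma \ref{size},
$$\frac{1-x}2\le\frac s{n'+1/4}\le\frac s{n'}-\frac1{5n^2}.$$
As $1+q^{-n/400}\le2^{1/(5n^2)}$ for large $n$, the claim follows from \eqref{small}.

Suppose $s>\eps_0n$. By \cite[Corollary 6.7]{LT1}, $|g^G|\ge|G|^{s/3n}$, so $\xi\ge\eps_0/6$. Thus
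$$\frac{1-x}2=\xi-\frac{\xi^2}2+o(1)\le\xi-\frac{\eps_0^2}{72}+o(1),$$
and the claim follows from Theorem \ref{additive}.

The optimality of $\frac12$ is shown in Example \ref{sharp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
If $1-\sqrt x\le2\eps$, then $(1-x)/2\ge(1-\eps)(1-\sqrt x)$, and Theorem \ref{A} applies. Otherwise use Theorem \ref{additive}, together with $\alpha=\sqrt x+o(1)$.
\end{proof}

We end with two examples showing that the results cannot be improved.

\begin{exa}\label{sharp}
Fix $0<a<1$. Let $g\in G$ be unipotent, trivial on a non-degenerate subspace of dimension $an+O(1)$, and regular on its orthogonal complement. The centralizer formulas in \cite{LS} give $x=a^2+o(1)$.

Let $q_1$ be the order of the field over which the natural module is defined. The permutation character on singular $1$-spaces (on all $1$-spaces for $\SL$) has at most three irreducible constituents. Its degree is at most $q_1^n$, and its value at $g$ is at least $q_1^{an-O(1)}$. So some non-trivial constituent $\chi$ satisfies
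$$|\chi(g)|\ge\chi(1)^{\sqrt x-o(1)}.$$
This character is trivial on the center, so the example applies to every $G/Z$.

Hence the exponent in Theorem \ref{B} is optimal. Since $(1-a)/(1-a^2)\to\frac12$ as $a\to1$, the constant in Theorem \ref{A} is optimal. Taking $a<\eps_0$ shows the same for the exponent in Theorem \ref{C}.
\end{exa}

\begin{exa}\label{transv}
Let $G=\SL_n(2)$, let $g$ be a transvection, and let $\chi$ be the character of degree $2^n-2$, so that $\chi(g)=2^{n-1}-2$. We have $|g^G|=(2^n-1)(2^{n-1}-1)$ and $\log_2|G|=n^2-\kappa+o(1)$, where $\kappa=-\sum_{i\ge1}\log_2(1-2^{-i})>0$. It follows that
$$\log_2\chi(1)^{\sqrt x}=n-1-\frac{\kappa+o(1)}{n^2}<\log_2\chi(g)$$
for large $n$. So Theorem \ref{B} is false with $\eps=0$, although Theorem \ref{A} holds with no error term.
\end{exa}

\section{An application to mixing times}

In this section, $G$ ranges over a sequence of finite quasisimple groups of Lie type whose natural dimension $n$ tends to infinity. Let $g\in G$ be non-central, let $s$ be the support of a lift of $g$, and put $x=\log_{|G|}|\CB_G(g)|$. Write $\mu$ and $\mu_G$ for the uniform distributions on $g^G$ and $G$.

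\begin{cor}\label{cutoff}
Fix $\eps>0$.
\begin{enumerate}[\rm(i)]
\item If $k\ge(1+\eps)/(1-\sqrt x)$, then $\|\mu^{*k}-\mu_G\|_1\to0$.
\item If $s<n/2$ and $k\le(1-\eps)n/s$, then $\|\mu^{*k}-\mu_G\|_1\to2$.
\end{enumerate}
In particular, if $s=o(n)$, the walk has cutoff at time $n/s\sim2\log|G|/\log|g^G|$.
\end{cor}

\begin{proof}
(i) By Cauchy--Schwarz, Plancherel's formula, and Theorem \ref{B}, for large $n$,
$$\|\mu^{*k}-\mu_G\|_1^2\le\sum_{\chi\ne1_G}\chi(1)^2|\tau_\chi(g)|^{2k}\le\sum_{\chi\ne1_G}\chi(1)^{-\eps}.$$
This tends to $0$ by \cite[Theorem 1.2]{LiSh}.

(ii) Work in the simply connected cover, and let $\lambda$ be the primary eigenvalue of a lift of $g$. A product of $k$ conjugates has a $\lambda^k$-eigenspace of dimension at least $\eps n$. The group has at most $q+1$ orbits on its natural module. So the expected cardinality of the $\lambda^k$-eigenspace of a uniformly random element is at most $q+1$. By Markov's inequality, the support of $\mu^{*k}$ occupies a proportion at most $n(q+1)q^{-\eps n}$ of $G$, and this tends to $0$.

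Finally, if $s=o(n)$, Lemma \ref{size} gives $1-\sqrt x\sim\frac12(1-x)\sim s/n$.
\end{proof}

For instance, two steps suffice for mixing whenever $|\CB_G(g)|\le|G|^{1/4-\eps}$. The elements of Example \ref{sharp} with $a>\frac12$ show that $\frac14$ is the exact threshold.

\end{document}
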